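\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\ph}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\nn}[1]{[\![#1]\!]}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}

\title{A coercive dynamic $\Phi^4_4$ model escapes triviality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
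We construct a non-Gaussian stationary continuum limit for a system of heat equations with a cubic non-linearity and additive space-time white noise in four space dimensions, where the equation is critical. The non-linearity is coercive but is not a gradient, which allows it to be asymptotically free. We prove a local bound that is uniform in the ultraviolet cutoff and in the initial and boundary data. It implies that the stationary solutions on $\R\times\R^4$ are tight, and we show that every limit point has a non-zero fourth cumulant. The proof combines a renormalisation group flow with the maximum principle.
\end{abstract}
\maketitle

\section{Introduction}

We study the system
\begin{equation}\label{e.formal}
(\partial_t-\Delta)u=-gF(u)+mu+\xi\qquad\text{on }\R\times\R^4 .
\end{equation}
Here $u$ takes values in $\R^n$, the map $F$ is \emph{cubic} (a homogeneous polynomial of degree three), $g>0$, $m$ is a matrix, and $\xi$ is a space-time white noise with independent components. Theorem~\ref{t.main} provides a coercive non-linearity and a renormalisation for which the regularised solutions come down from infinity uniformly in the cutoff, and for which the interaction survives the removal of the cutoff.

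In space dimension at most three, the non-linearity fades at small scales. For the scalar equation on the three-dimensional torus, local solutions were constructed by Hairer \cite{Ha}, Catellier and Chouk \cite{CC}, and Kupiainen \cite{Ku}. Mourrat and Weber \cite{MW} used the cubic damping to obtain bounds independent of the initial datum, and hence invariant measures. Moinat and Weber \cite{MoW} localised such bounds in space and time by means of the maximum principle. Duch, Gubinelli and Rinaldi \cite{DGR} combined the maximum principle with the flow equation of \cite{Du} to treat a fractional equation arbitrarily close to criticality.

In dimension four, the coupling is invariant under scaling, and stability competes with non-triviality. With the stable sign, the scaling limits of the scalar equilibrium model are Gaussian, as proved by Aizenman and Duminil-Copin \cite{ADC}. With the unstable sign, the model is \emph{asymptotically free}: its effective coupling vanishes logarithmically at small scales, and an interacting limit becomes possible. This was exploited in a hierarchical model by Gaw\k{e}dzki and Kupiainen \cite{GK}; a perturbative proposal with an imaginary coupling is in \cite{BGP}. The closest result to ours is due to Ferdinand \cite{Fe}. For $F(u)=-|u|^2u$ and $n$ large, he proves that regularised solutions on the torus, started from the stationary linear solution, converge up to a small random time. That non-linearity is not coercive, and neither global solutions nor an invariant measure are expected for it \cite[Remark~1.5 and Section~1.1]{Fe}.

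We show that one can have both stability and asymptotic freedom if $F$ is not required to be a gradient.

\subsection{Formal derivation of the flow of the coupling}

Linearise \eqref{e.formal} around a constant $v$. The Fourier mode with large wave vector $\zeta'$ has covariance
\[
\frac1{2|\zeta'|^{2}}-g\,\frac{DF(v)+DF(v)^{\mathsf T}}{4|\zeta'|^{4}}+\cdots .
\]
Insert this into the second-order Taylor expansion of $F$. The first term renormalises $m$. The second suggests that the effective non-linearity $G_s$ at scale $e^{-s}$ obeys
\[
\partial_sG_s=\frac{\beta(G_s)}{32\pi^2},\qquad\text{where}\quad \beta(F)(v):=\sum_{i=1}^nD^2F(v)[e_i,DF(v)e_i]
\]
and $(e_i)$ is the canonical basis. If
\begin{equation}\label{e.ray}
\beta(F)=-bF\quad\text{for some }b>0,
\end{equation}
then $G_s=32\pi^2F/(bs)$ is an asymptotically free trajectory.

We call $F$ \emph{coercive} with constant $c>0$, for a norm $|\cdot|$ on $\R^n$, if for every $v\ne0$ there is a linear form $l$ of norm one such that $l(v)=|v|$ and $l(F(v))\ge c|v|^3$. If $F=\nabla\cV$, then $\beta(F)=\frac12\nabla\operatorname{Tr}(\nabla^2\cV)^2$, so that \eqref{e.ray} forces $\cV\le0$ and excludes coercivity. This is the obstruction of Coleman and Gross \cite{CG}. In contrast,
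\[
F(u_1,u_2)=\bigl(u_1^3-8u_1u_2^2,\ u_2^3+\tfrac{19}{10}u_1^2u_2\bigr)
\]
satisfies \eqref{e.ray} with $b=\frac{62}5$, and is coercive for the norm $(\frac{19}{10}u_1^2+8u_2^2)^{1/2}$. Cross-couplings of opposite signs were studied in the physics literature by Young, Gorshkov, Foss-Feig and Maghrebi \cite{YGFM}, in connection with infrared fixed points below dimension four. We will use a matrix version of this example.

\subsection{Main result}

For $z=(t,x)\in\R^5$, we write $|z|=|t|^{1/2}+|x|$ and $\lambda z=(\lambda^2t,\lambda x)$, and similarly for frequencies $\zeta=(\zeta_0,\zeta')$. We set $Q_r=\{|z|<r\}$, $\eta^\lambda_z=\lambda^{-6}\eta(\lambda^{-1}(\cdot-z))$ and $\cL=\partial_t-\Delta$. We fix a Fourier multiplier $\Pi$ whose symbol is real, even in $\zeta_0$, radial in $\zeta'$, of Gevrey class $\frac32$, equal to $1$ for $|\zeta|\le1$ and to $0$ for $|\zeta|\ge2$. Given an integer $L$, let $\Pi_J$ have symbol $\Pi(L^{-J}\zeta)$. The regularised equation is
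\begin{equation}\label{e.reg}
\cL u=-g_JF_J(u)+m_Ju+\Pi_J\xi,\qquad g_J=\frac{32\pi^2}{bJ\log L}.
\end{equation}
A \emph{stationary solution} is a random smooth solution on $\R^5$ such that the law of $(u,\xi)$ is invariant under space-time translations.

\begin{thm}[a priori bound and non-triviality]\label{t.main}
Let $p_0\in[8,\infty)$. There exist integers $n,L$, constants $b,C>0$, a coercive cubic map $F_*$ on $\R^n$ and, for all large $J$, matrices $m_J$ and cubic maps $F_J\to F_*$ with the following properties.

\emph{(1)} There are random variables $\mathcal K_J$, functions of $\xi$ only, with $\sup_J\E[\mathcal K_J^{p_0}]<\infty$, such that almost surely every smooth solution $u$ of \eqref{e.reg} on $Q_4$ satisfies
\[
|\la u,\eta_z^\lambda\ra|\le C\lambda^{-1}\sqrt{\log(1/\lambda)}+\mathcal K_J
\]
for all $z\in Q_{1/2}$, $\lambda\le\frac12$, and $\eta$ supported in $Q_1$ with $\|\eta\|_{C^2}\le1$.

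\emph{(2)} Stationary solutions $u_J$ of \eqref{e.reg} exist. For every choice of them, the laws of $u_J$ are tight in $\mathcal S'(\R^5,\R^n)$, and every limit point as $J\to\infty$ is non-Gaussian.
\end{thm}

No initial or boundary condition is imposed in (1). Proposition~\ref{p.four} makes (2) quantitative: a normalised fourth cumulant at scale $\lambda=L^{-k}$ is of exact order $1/\log(1/\lambda)$, uniformly in the cutoff.

\begin{rem}
Compared with \cite{Fe}, our result is global in time and space, and covers arbitrary data. On the other hand, we only obtain limits in law along subsequences. We do not prove that the limit is unique or that it is a function of the noise.
\end{rem}

\begin{rem}
Our equation is not the Langevin dynamics of a Gibbs measure, and we make no claim of reflection positivity. There is thus no conflict with \cite{ADC}. By averaging, the limit can be chosen invariant under rotations of $\R^4$.
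\end{rem}

\subsection{Outline of the proof}

At scale $L^{-k}$ we multiply the rescaled field by $\sqrt{g_k}$. The non-linearity then has size one and the noise has variance $g_k$, so a fluctuation of fixed small size has probability $e^{-c/g_k}\approx L^{-c'bk}$. If $b$ is large, this beats the number $L^{6k}$ of boxes. A large number of components plays the same role in \cite{Fe}. Section~\ref{s.F} constructs non-linearities with $b$ arbitrarily large and with uniform bounds on size and coercivity.

In Section~\ref{s.flow} we define an effective force at each scale, following \cite{Ku}. We truncate its random coefficients before each step, so that the flow is defined on the whole space for every realisation. Section~\ref{s.exp} computes the flow of the coupling and shows that the noise generated by the non-linearity does not accumulate. Section~\ref{s.mom} bounds moments of order $1/g_k$, which shows that the truncation is rarely active, and selects the bare parameters. In Section~\ref{s.u} we apply the maximum principle to the effective equations, one scale at a time. Section~\ref{s.conc} concludes the proof. Two general lemmas are in the appendix.

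\section{Choice of the non-linearity}\label{s.F}

We identify a cubic map with its symmetric trilinear form, and write $|\cdot|_2$ for the Euclidean norm.

\begin{prop}\label{p.F}
There are $c,C>0$ such that for every large $N$ and $n=2N^2$, one can find a norm $|\cdot|\le C|\cdot|_2$ on $\R^n$ and a cubic map $F_*$ of trilinear norm at most $C$, coercive with constant $c$, such that $\beta(F_*)=-2NF_*$. Moreover, $e\cdot F_*(e)\neq0$ for some $e\in\R^n$.
\end{prop}

\begin{proof}
\emph{Step 1.} Let $u=(u_1,u_2)$ be a pair of real $N\times N$ matrices, $A_i=u_iu_i^{\mathsf T}$ and $r_i=\tr A_i$. Let $\varrho=2+\sqrt5$ and $\Gamma=\operatorname{diag}(\Gamma_1,\Gamma_2)=\operatorname{diag}(-\varrho,\varrho^{-1})$, so that $\Gamma_1\Gamma_2=-1$ and $\Gamma_1+\Gamma_2=-4$. We seek $F_*=\Gamma\nabla\cV$ with
\[
\cV=\tfrac14\tr(\alpha_1A_1^2+2\gamma A_1A_2+\alpha_2A_2^2)+\tfrac1{4N}\,r\cdot yr,
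\]
where $y$ is a symmetric $2\times2$ matrix. Since $\beta(\Gamma\nabla\cV)=\frac12\Gamma\nabla\operatorname{Tr}(\Gamma(\nabla^2\cV)^2)$, it suffices to solve
\begin{equation}\label{e.V}
\operatorname{Tr}(\Gamma(\nabla^2\cV)^2)+4N\cV=0 .
\end{equation}
The first block row of $\nabla^2\cV$ sends $(h_1,h_2)$ to
\begin{multline*}
(\alpha_1A_1+\gamma A_2)h_1+\alpha_1(h_1u_1^{\mathsf T}u_1+u_1h_1^{\mathsf T}u_1)+\gamma(h_2u_2^{\mathsf T}u_1+u_2h_2^{\mathsf T}u_1)\\
+\tfrac1N(yr)_1h_1+\tfrac2N\textstyle\sum_iy_{1i}\tr(u_i^{\mathsf T}h_i)\,u_1 .
\end{multline*}
Its squared Hilbert--Schmidt norm is
\begin{multline*}
N\tr\bigl[(\alpha_1A_1+\gamma A_2)^2+\alpha_1^2A_1^2+\gamma^2A_1A_2\bigr]\\
+3\alpha_1^2r_1^2+(2\alpha_1\gamma+\gamma^2)r_1r_2+2(yr)_1(2\alpha_1r_1+\gamma r_2)+(yr)_1^2,
\end{multline*}
plus terms $\tr A_iA_j$ with coefficients $O(1)$ and terms $r_ir_j$ with coefficients $O(1/N)$. The second row is obtained by exchanging the indices. Dividing the coefficients of $\tr A_iA_j$ by $N$, we turn \eqref{e.V} into six polynomial equations in $(\alpha_1,\alpha_2,\gamma,y,1/N)$. At $1/N=0$, with $a_i=\Gamma_i\alpha_i$, the first three are
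\[
2a_i^2+a_i-\gamma^2=0\quad(i=1,2),\qquad\gamma(a_1+a_2+1-2\gamma)=0 .
\]
They are solved by $a_1=a_2=\frac12$, $\gamma=1$, with Jacobian determinant $-6$. Let $x=\Gamma y$ and $\mathsf i=\left(\begin{smallmatrix}0&\Gamma_1\\ \Gamma_2&0\end{smallmatrix}\right)$, so that $\mathsf i^2=-1$. The other three equations become
\[
x^2+x(1+\mathsf i)+(1+\mathsf i)x+x+\tfrac34-\mathsf i=0,\quad\text{that is,}\quad(x+\tfrac32+\mathsf i)^2=\tfrac12+4\mathsf i .
\]
The principal square root of $\frac12+4i$ has real part $\frac12(1+\sqrt{65})^{1/2}>\frac32$. This gives a solution $x=x_0+x_1\mathsf i$ with $x_0>0$, and $\Gamma^{-1}x$ is symmetric. The linearisation in $x$ is injective, since both eigenvalues of $x+\frac32+\mathsf i$ have positive real part. The implicit function theorem now solves \eqref{e.V} for large $N$, with coefficients that converge to these values. On $\{u_2=0\}$ we have $u\cdot F_*(u)=4\Gamma_1\cV\not\equiv0$, which provides $e$.

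\emph{Step 2.} Let $\tau=\frac1N\tr$ and $\mathsf q(u)=\varrho^{-1}A_1+\varrho A_2$. For a constant $\Lambda$ to be chosen, set
\[
|u|^2=\|\mathsf q(u)\|_{\rm op}+\Lambda\tau(\mathsf q(u)).
\]
This is a supremum of non-negative quadratic forms. It defines a norm equivalent to $\|u_1\|_{\rm op}+\|u_2\|_{\rm op}$, uniformly in $N$. Hence $|u|\le C|u|_2$, and the maps $A_iu_j$ and $\tau(A_i)u_j$ have bounded trilinear norms. It is therefore enough to prove coercivity with the limiting coefficients, that is, for
\[
F(u)=\bigl((\tfrac12A_1-\varrho A_2+s_1)u_1,\ (\varrho^{-1}A_1+\tfrac12A_2+s_2)u_2\bigr),\qquad s=xr/N .
\]
The mixed terms cancel in
\[
D\mathsf q(u)[F(u)]=(\varrho^{-1}A_1^2+\varrho A_2^2)+2(\varrho^{-1}s_1A_1+\varrho s_2A_2).
\]
The first bracket is at least $c\,\mathsf q^2$, by operator convexity of the square. The second has norm at most $C\tau(\mathsf q)\|\mathsf q\|_{\rm op}$, and its normalised trace is $x_0(\varrho^{-1}\tau(A_1)^2+\varrho\tau(A_2)^2)\ge0$. Let $v$ be a unit top eigenvector of $\mathsf q(u)$, and define $l$ by
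\[
2|u|\,l(h)=v\cdot D\mathsf q(u)[h]v+\Lambda\tau(D\mathsf q(u)[h]).
\]
Then $l(u)=|u|$, and $l$ has norm one by the Cauchy--Schwarz inequality. Finally,
\[
2|u|\,l(F(u))\ge c\|\mathsf q\|_{\rm op}^2-C\tau(\mathsf q)\|\mathsf q\|_{\rm op}+c\Lambda\tau(\mathsf q)^2\ge\tfrac c2\|\mathsf q\|_{\rm op}^2
\]
for some $\Lambda$ independent of $N$.
\end{proof}

\section{The effective equations}\label{s.flow}

In this section we define the flow and collect its basic properties. From now on $b=2N$, and norms of vectors and multilinear maps refer to Proposition~\ref{p.F}.

\medskip\noindent\textbf{Conventions.} We fix, in this order, a large integer $L\ge400$, a small $R$, a small $\delta$ with $\delta^{3/8}\le R^4$, a large $N$ and a large $k_0$. Constants $C_L$ depend only on $L$. The letter $\ka$ denotes an arbitrarily small positive exponent, which may change from line to line. Constants in $\ls$ may depend on $L,R,\ka$, but \emph{not} on $\delta$ or $N$. No constant depends on $k_0$, $J$ or the bare parameters. Only finitely many values of $\ka$ are needed before $k_0$ is fixed, so any constant depending on $N$ can be absorbed into $g_k^{-\ka}$ for $k\ge k_0$. The \emph{spectrum} of a function is the support of its Fourier transform.

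We write $\|\cdot\|_p$ for the $L^p$ norm in probability, with $p$ always an even integer. By a net argument, the norm of a $q$-linear map on $\R^n$, $q\le3$, is at most $16$ times the maximum of $5^{4n}$ fixed scalar evaluations on unit vectors and unit linear forms. For $p\ge n$, scalar moment bounds thus extend to such maps with an absolute constant. For $p<n$ we use $\|\cdot\|_p\le\|\cdot\|_n$ and absorb the loss into $g_k^{-\ka}$.

\subsection{Operators}
An \emph{operator of order $q\ge0$} is a random symmetric multilinear map
\[
T(\ph_1,\dots,\ph_q)(z)=\int T(z;y)[\ph_1(z+y_1),\dots,\ph_q(z+y_q)]\,\nu(dy),
\]
where $\nu$ is a deterministic measure on $(\R^5)^q$ and the kernel is stationary in $z$. An operator of order $0$ is a random field. With $w(y)=\exp(\max_i|y_i|^{1/2})$, we set
\[
\nn T_p=\int\|T(0;y)\|_p\,\nu(dy),\qquad\|T\|=\int w(y)\sup|T(z;y)|\,\nu(dy),
\]
the supremum being over $z$ and all realisations. For a series $W(\ph)=\sum_qW^q(\ph,\dots,\ph)$, let $\|W\|_r=\sum_qr^q\|W^q\|$. The weight is submultiplicative, so $\|W\circ\Theta\|_r\le\|W\|_{\|\Theta\|_r}$. The norms $\nn\cdot_p$ satisfy H\"older's inequality under composition.

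Let $\Pi_-,\Pi_+,P$ have symbols $\Pi(L\zeta),\Pi(L^{-1}\zeta),\Pi(2^{-1}\zeta)$. Their kernels decay faster than any power of $w^{-1}$. For a cubic map $F$, we write $[F](\ph)=\Pi F(P\ph)$.

\subsection{Definition of the flow}
The field $\xi_k=L^{-3k}\xi(L^{-k}\cdot)$ is a white noise, and we set $\Xi_k=\sqrt{g_k}\,\Pi\xi_k$. The effective equation at \emph{level} $k$ has the form
\begin{equation}\label{e.eff}
\cL_k\ph=\Xi_k+W_k(\ph),
\end{equation}
where $\cL_k$ is a combination of $\partial_t$ and $\partial_{x_i}\partial_{x_j}$ with constant matrix coefficients. For $\ph=\sqrt{g_J}L^{-J}u(L^{-J}\cdot)$, equation \eqref{e.reg} is \eqref{e.eff} with
\[
\cL_J=\cL,\qquad W_J(\ph)=-F_J(\ph)+\mu_J\ph,\qquad\mu_J=L^{-2J}m_J .
\]
At any level, define $\mu_kv=\E W_k^1(v)$ and $F_k(v)=-\E W_k^3(v,v,v)$ by evaluation on constant functions $v$. Set
\[
T^q_k=W^q_k\ \ (q\le2),\quad T_k^3=W_k^3+[F_k],\quad f_k=W^0_k,\quad(d_0,d_1,d_2,d_3)=(\tfrac32,\tfrac32,\tfrac34,\tfrac34).
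\]
\emph{At level $J$, the multipliers $\Pi$ and $P$ in formulas for the force and its increment are read as the identity}; thus $T^3_J=0$. For $k<J$, the kernels of $W_k$ are taken with respect to Lebesgue measure. We consider the conditions
\begin{equation}\tag{A$_k$}
|\mu_k|\le k^{-9/10},\qquad|F_k-F_*|\le k^{-1/10},
\end{equation}
\begin{equation}\tag{B$_k$}
\begin{gathered}
|\cL_k-\cL|\le k^{-1/2},\qquad\|W_k^{\ge4}\|_R\le R^4,\\
\|T_k^q(0;y)\|_p\le(g_kp)^{d_q/2}w(y)^{-2}\quad\text{if }k<J,\ q\le3,\ p\le\delta/g_k .
\end{gathered}
\end{equation}
Here $|\cL_k-\cL|$ measures the coefficients. Note that (B$_J$) holds.

Assuming (A$_k$) and (B$_k$), we define level $k-1$. Let
\[
K_k=(1-\Pi_-)\cL_k^{-1},\qquad X_k=K_k\Xi_k .
\]
Decompose $1-\Pi_-$ into dyadic annuli. After rescaling, the resulting symbols are uniformly Gevrey, and the $i$-th piece of $K_k$ has norm at most $C_L4^{-i}$. Hence $\|K_k\|\le C_L$. Since $|\cdot|\le C|\cdot|_2$, we also have $\|X_k(0)\|_p+\|\Xi_k(0)\|_p\ls(g_kp)^{1/2}$ for $p\ge n$.

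Let $\bar X_k(z)$ and $\bar\Xi_k(z)$ be the radial projections of $X_k(z)$ and $\Xi_k(z)$ onto the ball of radius $\delta^{3/8}$. Let $\bar T_k^q(z;y)$ be that of $T_k^q(z;y)$ onto the ball of radius $3\delta^{d_q/2}w(y)^{-2}$. These projections are odd and $2$-Lipschitz. Set
\[
\bar W_k=-[F_k]+\sum_{q\le3}\bar T_k^q+W_k^{\ge4},
\]
except that $\bar T_J^q=T_J^q$ and $\bar W_J=W_J$. If $\ph$ solves \eqref{e.eff}, then $(1-\Pi_-)\ph=X_k+K_kW_k(\ph)$. Accordingly, we define the series $\Theta_k$, $V_k$ and the \emph{increment} $I_k$ by
\begin{equation}\label{e.fix}
\Theta_k=\bar X_k+K_kV_k,\qquad V_k(\ph)=\bar W_k(\ph+\Theta_k(\ph)),\qquad I_k=V_k-\bar W_k .
\end{equation}
Lemma~\ref{l.det} below solves this equation. The convolution operator $\E I_k^1$ commutes with $x\mapsto-x$. On polynomials of parabolic degree at most two, it therefore agrees with $\mu_k'+Z_k$, where $\mu'_k$ is a matrix and $Z_k$ is a combination of $\partial_t$ and $\partial_{x_i}\partial_{x_j}$. Let $F_k'(v)=\E I^3_k(v,v,v)$. With $a_k=(k/(k-1))^{1/2}$, define the rescaling from level $k$ to level $k-1$ by
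\[
(SW)(\ph)=\Pi\Bigl[a_kL^3\,W\bigl((a_kL)^{-1}(P\ph)(L^{-1}\cdot)\bigr)(L\,\cdot)\Bigr],
\]
and set
\begin{equation}\label{e.step}
\cL_{k-1}=\cL_k-Z_k,\qquad W_{k-1}=S(W_k+I_k)-Z_kP .
\end{equation}
It follows that
\begin{equation}\label{e.par}
\mu_{k-1}=L^2(\mu_k+\mu_k'),\qquad F_{k-1}=(1-\tfrac1k)(F_k-F_k').
\end{equation}
Put $\hat I^1_j=I_j^1-(\mu_j'+Z_j)P$, $\hat I_j^3=I_j^3-[F_j']$, and $\hat I_j^q=I_j^q$ otherwise. Iterating \eqref{e.step} gives, for $k<J$,
\begin{equation}\label{e.duh}
W_k=-[F_k]+\mu_k\Pi+Z_{k+1}(\Pi-P)+\sum_{k<j\le J}S^{j-k}\hat I_j .
\end{equation}
The construction commutes with $(\xi,\ph)\mapsto(-\xi,-\ph)$. Operators of even order are thus odd in $\xi$, and in particular centred.

\begin{thm}[control of the flow]\label{t.flow}
For every $J>k_0$, there are $\mu_J$ and $F_J$ such that \emph{(A$_k$)} and \emph{(B$_k$)} hold for all $k_0\le k\le J$.
\end{thm}

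The proof ends in Section~\ref{s.mom}. Until then, we make the \textbf{standing assumption} that (A$_j$) and (B$_j$) hold for $k\le j\le J$, for some $k>k_0$, and $j$ denotes one of these levels.

\subsection{First estimates}

\begin{lem}\label{l.det}
Equation \eqref{e.fix} has a solution with $\|\Theta_j\|_{R/2}\le C_LR^3$ and $\|I_j\|_{R/2}\le C_LR^5$. Moreover, $\|W_{j-1}^{\ge4}\|_R\le R^4$.
\end{lem}
\begin{proof}
We have $\|\bar W_j\|_R\le C_LR^3$. On the ball $\|\Theta\|_{R/2}\le R/4$, the map $\Theta\mapsto\bar W_j\circ({\rm Id}+\Theta)$ is therefore $C_LR^2$-Lipschitz. The contraction principle gives the first two bounds. For $T$ of order $q\ge1$, we have $\|ST\|\le C_0^{q+1}L^{3-q}\|T\|$ with $C_0$ absolute. Hence $\|W^{\ge4}_{j-1}\|_R\le16C_0^5L^{-1}(R^4+C_LR^5)\le R^4$.
\end{proof}

The effect of the truncation is measured by
\[
h_j(z)=|\Xi_j-\bar\Xi_j|(z)+|X_j-\bar X_j|(z)+\sum_{q\le3}\int|T_j^q-\bar T_j^q|(z;y)\,dy .
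\]
Each truncation radius is at least three times the $L^s$ norm of the truncated variable, where $s$ is the largest even integer not exceeding $\delta/g_j$. Markov's inequality gives
\begin{equation}\label{e.defect}
\|h_j(0)\|_p\ls3^{-\delta/(g_jp)}\qquad(p\le\delta/g_j).
\end{equation}

Let $\theta_j=\Theta_j(0)$ and $U_j(\ph)=\bar W_j(\theta_j+\ph)$. Dropping the index $j$, we have
\begin{equation}\label{e.UV}
U^q=\sum_{r\ge0}\binom{q+r}r\bar W^{q+r}(\theta^{\otimes r},\cdot),\qquad V(\ph)=U\Bigl(\ph+K\sum_{q\ge1}V^q(\ph)\Bigr).
\end{equation}
In particular, with $E={\rm Id}+KV^1$,
\begin{equation}\label{e.V123}
\begin{gathered}
V^0=U^0,\qquad V^1=U^1E,\qquad V^2=U^2(E,E)+U^1KV^2,\\
V^3=U^3(E,E,E)+2U^2(E,KV^2)+U^1KV^3 .
\end{gathered}
\end{equation}
We say that $T$ has \emph{degree} $d$ if $\nn T_p\ls(g_jp)^{d/2-\ka}$ for all $p$. Degrees add under composition.

\begin{lem}\label{l.deg}
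The operators $\theta_j,I_j^0,I_j^1,I_j^2,I_j^3$ have degrees $1,\frac52,\frac74,1,1$ respectively.
\end{lem}
\begin{proof}
The field $\bar X$ has degree $1$. The operator $\bar T^q$ has degree $d_q$, by (B$_j$) for $p\le\delta/g_j$ and by the truncation for larger $p$ (by (A$_J$) if $j=J$). From \eqref{e.fix}, $\|\theta\|_p\le\|\bar X\|_p+C_L\|\bar T^0\|_p+\frac12\|\theta\|_p$, so $\theta$ has degree $1$. Since $|\theta|\le R/4$, the part $r\ge r_0$ of the series in \eqref{e.UV} has degree $r_0$. Hence $U^q-\bar W^q$ has degree $\frac52,\frac74,1,1$ for $q=0,1,2,3$. The norms $\|U^q\|$ and $\|V^q\|$ are $\ls1$. By \eqref{e.V123}, $U^1,V^1$ have degree $\frac32$ and $U^2,V^2$ have degree $\frac34$. Then $V^1-U^1$ has degree $3$, while $V^2-U^2$ and $V^3-U^3$ have degree $\frac32$.
\end{proof}

Next we show that the flow depends weakly on distant noise. Let $\tilde\xi_j$ coincide with $\xi_j$ on a set containing $z+Q_r$, and with an independent copy elsewhere. We mark with a tilde the objects built from $\tilde\xi_j$.

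\begin{lem}[locality]\label{l.loc}
For $p\le\delta/g_j$, $q\le5$, and $T$ among $W_j^q,\bar W_j^q,\Theta_j^q,V_j^q,I_j^q,X_j$,
\begin{equation}\label{e.loc}
\Bigl\|\int|T-\tilde T|(z;y)\,\nu(dy)\Bigr\|_p\ls e^{-c\sqrt r},
\end{equation}
with $c>0$ absolute.
\end{lem}
\begin{proof}
For the Gaussian field $X_j$, this follows from the decay of the kernel of $K_j\Pi$, with $c=1$. Let $\mathsf d_W(z)=\sum_qR^q\int|W^q_j-\tilde W^q_j|(z;y)\,\nu(dy)$. Define $\mathsf d_\Theta,\mathsf d_V,\mathsf d_I$ likewise with $R/2$ in place of $R$. Changing one factor at a time in \eqref{e.fix}, we get
\[
\mathsf d_V\le2\mathsf d_W+\nu_1*\mathsf d_\Theta,\qquad\mathsf d_\Theta\le2|X-\tilde X|+|K|*\mathsf d_V,
\]
for a deterministic measure with $\int w\,d\nu_1\le C_LR^2$. Summing a Neumann series gives
\begin{equation}\label{e.lip}
\mathsf d_\Theta+\mathsf d_V+\mathsf d_I\le\nu_2*(\mathsf d_W+|X-\tilde X|),\qquad\textstyle\int w\,d\nu_2\ls1 .
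\end{equation}
Let $\omega_j(r)$ be the supremum of $\|\mathsf d_W(z)\|_p$ over all admissible $\tilde\xi_j$. Then $\omega_J=0$, and $\omega_j\ls1$ by (B$_j$). By \eqref{e.step} and \eqref{e.lip}, splitting each convolution at half the available distance,
\[
\omega_j(r)\ls\omega_{j+1}(Lr/4)+e^{-\sqrt{r/2}} .
\]
Iteration yields $\omega_j(r)\ls e^{-\sqrt{r/2}}$, and \eqref{e.lip} gives the remaining cases.
\end{proof}

Finally, we describe $S^i$. The intermediate cutoffs act trivially, so $S^i$ is given by the same formula as $S$, with $L^i$ in place of $L$ and $a=(j/(j-i))^{1/2}$ in place of $a_k$. If $\pi$ and $\rho$ are the kernels of $\Pi$ and $P$, and $T$ has order $q$, then
\begin{equation}\label{e.Si}
S^iT(0;y)=a^{1-q}L^{(3-q)i}\int L^{-6i}\pi(L^{-i}z)\,T\bigl(\rho(L^{-i}\cdot-y_1),\dots,\rho(L^{-i}\cdot-y_q)\bigr)(z)\,dz .
\end{equation}
For $q\le3$ we will use three consequences of this formula.

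(S1) For centred $T$, the integral is an average over $M=L^{6i}$ unit boxes. Lemma~\ref{l.avg} applies to it, uniformly in $y$.

(S2) Let $T$ be deterministic, with $\|T\|\ls1$. Suppose that $q=1$ and $T$ annihilates polynomials of parabolic degree at most two, or that $q=3$ and $T$ annihilates constants. Taylor's formula and H\"older's inequality give
\[
|S^iT(0;y)|\ls L^{-i}\int(1+\max_l|y'_l|)^3|T(0;y')|\,\nu(dy')\ls L^{-i}\nn T_2^{1-\ka}.
\]
This applies to $\E\hat I^1_j$ and $\E\hat I_j^3$. The same use of H\"older's inequality shows that $|\mu_j'|+|Z_j|\ls\nn{I_j^1}_2^{1-\ka}$.

(S3) Since $L\ge400$, we have $w(L^{-i}y)^{20}\le w(y)$, and therefore
\[
\|S^iT(0;y)\|_p\ls aL^{3i}w(y)^{-20}\int w(y')\|T(0;y')\|_p\,\nu(dy').
\]

\section{Expansion of the effective force}\label{s.exp}

In this section we estimate moments of fixed order, and constants $C$ may depend on $N$. We write $T_j=\cO(d)$ if, for all $p$ and $\ka$, there is $C$ such that $\nn{T_j}_p\le Cj^{-d/2+\ka}$ for $j\ge C$. An operator of degree $d$ is $\cO(d)$. By \eqref{e.defect}, removing the bars costs $\cO(d)$ for every $d$, and we do so without comment.

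\begin{thm}\label{t.exp}
We have $\mu_j'=\cO(2)$, $Z_j=\cO(\frac{18}5)$, $F_j'=\cO(\frac95)$, and
\begin{gather}
F_j'=\frac{\beta(F_j)}{bj}+\cO(\tfrac52)\qquad\text{for }j<J,\label{e.beta}\\
\|f_j(0)\|_2\le Cj^{-1+\ka}.\label{e.noise}
\end{gather}
\end{thm}

All operators below are obtained from those of Lemma~\ref{l.loc} by a bounded number of compositions, with sums and rescalings over $O(\log j)$ levels. They therefore satisfy \eqref{e.loc} with an extra factor $j^C$ and a smaller $c$, and the integral in (S3) is at most $j^C$. Such factors cost only $j^\ka$ in Lemma~\ref{l.avg}. Let $T_j=\cO(d)$ be such an operator, of order $q\le5$. Then
\begin{equation}\label{e.rule}
\nn{S^iT_j}_p\le Cj^{-d/2+\ka}\times
\begin{cases}(j/(j-i))^{1/2}&\text{if }q=0\text{ and }\E T_j=0,\\
L^{-i/2}&\text{if }q\in\{1,2,3\}\text{ and }\E T_j\text{ is zero or as in (S2)},\\
L^{-i}&\text{if }q\ge4 .
\end{cases}
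\end{equation}
Indeed, Lemma~\ref{l.avg} with $\alpha=\frac23$ gains a factor $L^{-3i}$ in \eqref{e.Si}. Together with (S2), this bounds the kernel uniformly in $y$, and a small power of (S3) makes the bound integrable. The case $q\ge4$ is immediate.

\begin{lem}\label{l.size}
We have
\[
W_j^2,W_j^4=\cO(1),\qquad W_j^1,T_j^3,I_j^3=\cO(\tfrac95),\qquad I_j^1=\cO(2),\qquad I_j^0=\cO(\tfrac{14}5).
\]
\end{lem}
\begin{proof}
We use \eqref{e.UV} and \eqref{e.duh}, \eqref{e.rule} in turn. From $I^2=\cO(1)$ we get $W^2=\cO(1)$. This gives $I^1=\cO(2)$, and then $W^1=\cO(\frac95)$ by (A$_j$). Every term of $I^4$ contains one of $\theta,U^1,V^1,U^2,V^2$, so $I^4$ and $W^4$ are $\cO(1)$. By \eqref{e.V123}, $I^3=\cO(\frac95)$, whence $T^3=\cO(\frac95)$. Finally, $I^0=W^1\theta+\cO(3)$.
\end{proof}

In particular $F_{j+1}=F_j+\cO(\frac95)$. Define
\[
\vt_j=P(X_j+K_jV_j^0),\qquad Y_j=a_{j+1}L\vt_{j+1}(L\,\cdot),\qquad Y_J=0 .
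\]
Up to truncation, $\vt_j=P\theta_j$. The spectrum of $\vt_j$ avoids $\{|\zeta|<1/L\}$, and that of $Y_j$ avoids $\{|\zeta|<1\}$. In $S^iT$, the output and up to four inputs of $T$ have frequencies of total size at most $18L^{-i}$. Hence:
\begin{itemize}
\item[(V)] A deterministic translation-invariant operator of order at most five, with one argument set equal to $\vt_j$, is annihilated by $S^2$. With one argument set equal to $Y_j$, it is annihilated by $S$.
\end{itemize}
Let $H=(1-\Pi)\cL^{-1}$ and $H'=(\Pi-\Pi_-)\cL^{-1}$. The convention $\Pi=P=1$ at level $J$ applies to $\vt_J,H,H'$. For a multiplier $G$, we set $\cT_G(u)=\Pi\,DF_j(u)\,GF_j(u)$. Let $\Upsilon_j$ be the matrix field $-3F_j(2Y_j+\vt_j,\vt_j,\cdot)$.

\begin{lem}\label{l.shape}
We have
\begin{align*}
W_j^2&=-3\Pi F_j(Y_j,P\cdot,P\cdot)+\cO(\tfrac{14}5),&I_j^1&=\Pi\Upsilon_jP+\cO(\tfrac{18}5),\\
W^4_j&=D\cT_H(P\cdot)[Y_j]+\cO(2),&W_j^5&=\cT_H(P\cdot)+\cO(1).
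\end{align*}
\end{lem}
\begin{proof}
By \eqref{e.V123}, $I^2=-3\Pi F(\vt,P\cdot,P\cdot)+\cO(\frac{14}5)$. Insert this into \eqref{e.duh}. By (V), only the main term from level $j+1$ survives, and the remainders are summed with \eqref{e.rule}. This gives $W^2$. The formula for $I^1$ follows from $I^1=2W^2(\theta,\cdot)+3W^3(\theta,\theta,\cdot)+\cO(\frac{18}5)$. We also record that
\begin{equation}\label{e.U2}
U^2,V^2=-3\Pi F(Y+\vt,P\cdot,P\cdot)+\cO(\tfrac{14}5),\qquad U^3,V^3=-[F]+\cO(\tfrac95),
\end{equation}
and that $PK\Pi=H'+\cO(1)$ by (B$_j$).

Next, $I^5=3U^3(\cdot,\cdot,KV^3)+\cO(1)=\cT_{H'}(P\cdot)+\cO(1)$. In $S^i\cT_{H'}(P\cdot)$, the argument of $H'$ has frequencies at most $12L^{-i}$. The term thus vanishes for $i\ge2$. For $i=1$, we may replace $H'$ by $H+H'=(1-\Pi_-)\cL^{-1}$, which rescales to $H$. This gives $W^5$. Finally,
\begin{align*}
I^4&=5W^5(\theta,\cdot)+2U^2(\cdot,KV^3)+3U^3(\cdot,\cdot,KV^2)+\cO(2)\\
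&=D\cT_{H+H'}(P\cdot)[\vt]+D\cT_{H'}(P\cdot)[Y]+\cO(2),
\end{align*}
and (V) gives $W^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.exp}]
The bounds on $\mu_j'$ and $F'_j$ follow from Lemma~\ref{l.size}. The operator $\Pi\,\E[\Upsilon_j]P$ acts on polynomials as a constant matrix, so Lemma~\ref{l.shape} gives $Z_j=\cO(\frac{18}5)$.

\emph{Step 1.} We prove \eqref{e.beta}. By \eqref{e.UV} and \eqref{e.V123},
\[
I^3=4W^4(\theta,\cdot)+10W^5(\theta,\theta,\cdot)+2U^2(\cdot,KV^2)+3U^3(\cdot,\cdot,KV^1)+U^1KV^3+\cO(3).
\]
Evaluate at a constant $v$ and take expectations. Since $K$ annihilates the constants $\E V^1v$ and $F(v)$, \eqref{e.U2} shows that the fourth and fifth terms contribute $\cO(\frac{18}5)$. Let $A=DF_j(v)$, $B=D^2F_j(v)$ and $u=Y+\vt$. Up to $\cO(3)$, the first two terms add up to $\frac12D^2\cT_H(v)[u,u]-\frac12D^2\cT_H(v)[Y,Y]$, and the third is $\Pi B(u,H'Au)$. Since $H$ annihilates constants,
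\[
F_j'(v)=\E B\bigl(u,(H+H')Au\bigr)-\E B(Y,HAY)+\cO(3).
\]
Up to $\cO(\frac32)$, the fields $u$ and $Y$ equal $\sqrt{g_j}(\Pi_+-\Pi_-)\cL^{-1}\xi_j$ and $\sqrt{g_j}(\Pi_+-\Pi)\cL^{-1}\xi_j$. Hence $F_j'=g_j\mathcal I\beta(F_j)+\cO(\frac52)$, where
\[
\mathcal I=\int\bigl[(1-\Pi_-)(\Pi_+-\Pi_-)^2-(1-\Pi)(\Pi_+-\Pi)^2\bigr]\frac{|\zeta'|^2}{(\zeta_0^2+|\zeta'|^4)^2}\frac{d\zeta}{(2\pi)^5}.
\]
The bracket equals $\chi(L\zeta)-\chi(\zeta)$ with $\chi=(1-\Pi)^3$, and the density is homogeneous of degree $-6$. By Frullani's formula along each dilation orbit, we may replace $\chi$ by $\mathbf 1_{|\zeta'|>1}$. Thus
\[
\mathcal I=\int_{1/L<|\zeta'|<1}\frac{d\zeta'}{4|\zeta'|^4(2\pi)^4}=\frac{\log L}{32\pi^2},
\]
which gives \eqref{e.beta}.

\emph{Step 2.} To prove \eqref{e.noise}, we isolate a martingale difference in $I_j^0$. Let $m=\lceil\log j\rceil$ and $l=l(j)=j+m+2$. Objects of level larger than $J$ are set to zero. Expand $W_j^1-\E W_j^1$ using \eqref{e.duh} and Lemma~\ref{l.shape}; by \eqref{e.rule}, levels beyond $j+m$ contribute $\cO(4)$. We obtain
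\begin{multline}\label{e.I0}
I_j^0=(\E W_j^1)(X_j+K_jV_j^0)-\Pi F_j(3Y_j+\vt_j,\vt_j,\vt_j)\\
+\sum_{i=1}^mL^{2i}\,\Pi\bigl[(\Upsilon_{j+i}-\E\Upsilon_{j+i})(L^i\cdot)\,\vt_j\bigr]+\cO(\tfrac{23}5).
\end{multline}
The first term is annihilated by $S^2$. For $j\le i<l$, \eqref{e.rule} gives $f_i=S^{l-i}f_l+\cO(\frac{14}5)$, so that
\[
\vt_i=X_i+\sigma_i+\cO(\tfrac{14}5),\qquad\sigma_i:=K_iS^{l-i}f_l=\cO(\tfrac32).
\]
Substitute this into the cubic terms of \eqref{e.I0} and expand, centring each monomial of $\Upsilon_{j+i}$ separately. Let $I_j^\sharp$ be the sum of the terms that contain only factors $X$ and at most one factor $\sigma$. By \eqref{e.rule} with $q=1$, we have $I_j^\sharp=\cO(3)$, and the other terms are $\cO(4)$. Therefore
\[
S^2I_j^0=S^2(I^\sharp_j+I_j^\flat),\qquad I^\flat_j=\cO(4),
\]
where $I^\sharp_j$ and $I^\flat_j$ are odd in $\xi$.

Let $\cG_l$ be generated by the Fourier modes of $\xi$ with $|\zeta|\ge L^l$. Then $W_l$ is $\cG_l$-measurable, and the family $(X_i)_{i<l}$ is independent of $\cG_l$. In $\E[I_j^\sharp\mid\cG_l]$, the terms without $\sigma$ vanish by parity. The others are deterministic convolution operators applied to some $\sigma_i(L^{i-j}\cdot)$, whose spectrum avoids $\{|\zeta|<1/L\}$. Hence $\E[S^2I_j^\sharp\mid\cG_{l(j)}]=0$. Note also that $I_j^\sharp$ is $\cG_{j-1}$-measurable.

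\emph{Step 3.} Fix a level $j_0\ge k$. By \eqref{e.duh},
\[
f_{j_0}=SI^0_{j_0+1}+\sum_{j\ge j_0+2}S^{j-j_0}(I_j^\sharp+I_j^\flat).
\]
By Step 2, $S^{j-j_0}I^\sharp_j$ and $S^{j'-j_0}I^\sharp_{j'}$ are orthogonal whenever $j'>l(j)$. Using \eqref{e.rule} with $q=0$, we conclude that
\[
\|f_{j_0}(0)\|_2\le Cj_0^{-7/5+\ka}+C\Bigl(\sum_{j>j_0}\frac j{j_0}\,j^{-3+\ka}\log j\Bigr)^{1/2}+C\sum_{j>j_0}\Bigl(\frac j{j_0}\Bigr)^{1/2}j^{-2+\ka}\le Cj_0^{-1+\ka}.\qedhere
\]
\end{proof}

\section{A priori estimate on the effective force}\label{s.mom}

We now close the induction and choose the bare parameters. In the next proof it is essential that constants do not depend on $N$ or $\delta$.

\begin{prop}\label{p.close}
Under the standing assumption, \emph{(A$_{k-1}$)} implies \emph{(B$_{k-1}$)}. Moreover, $\|f_{k-1}(0)\|_p\ls(g_{k-1}p)^{1-\ka}$ for $p\le\delta/g_{k-1}$.
\end{prop}
\begin{proof}
The bound on $W^{\ge4}_{k-1}$ is in Lemma~\ref{l.det}. That on $\cL_{k-1}$ follows by summing $Z_j=\cO(\frac{18}5)$. Write $g=g_{k-1}$ and let $p\le\delta/g$.

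Let $q\in\{1,2,3\}$, and let $d'=\frac74,1,1$ be the corresponding degree of $I^q$. By Lemmas~\ref{l.deg} and~\ref{l.loc}, we can apply Lemma~\ref{l.avg} to $I_j^q$ with $\alpha=\frac12-\ka$. Since $(1\wedge p/M)^{1/2}\le(p/M)^{1/2-\ka}$, the centred average is $\ls(gp)^{d'/2-\ka}M^{-1/2+\ka}$. This beats the factor $L^{(3-q)i}\le M^{1/3}$ in \eqref{e.Si}. The means are handled by (S2), and $|\mu_{k-1}|+|Z_k|\le g^{7/8}$. Summing in \eqref{e.duh} gives
\[
\|T^q_{k-1}(0;y)\|_p\ls(gp)^{d'/2-\ka}.
\]
On the other hand, \eqref{e.step}, (B$_k$) and (S3) with $i=1$ bound the same quantity by a constant times $w(y)^{-20}$. The geometric mean with weights $\frac9{10}$ and $\frac1{10}$ yields
\[
\|T^q_{k-1}(0;y)\|_p\ls(gp)^{9d'/20-\ka}w(y)^{-2}.
\]
Since $\frac9{10}d'>d_q$ and $gp\le\delta$, this implies the required bound for $\delta$ small.

For $q=0$, let $m=\lceil\log k\rceil$ and write
\[
f_{k-1}=S^mf_{k-1+m}+\sum_{i=1}^mS^iI^0_{k-1+i}.
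\]
We apply Lemma~\ref{l.avg} with $\alpha=\frac23$. For the first term we use (B$_{k-1+m}$) for the high moments and \eqref{e.noise} for the second moment. For the others we use that $I^0$ has degree $\frac52$. The result is
\[
\|f_{k-1}(0)\|_p\ls\sqrt p\,g^{1-\ka}+L^{-m/2}+\sum_{i=1}^m\bigl(\sqrt p\,g^{5/4-\ka}+(gp)^{5/4-\ka}L^{-i/2}\bigr)\ls(gp)^{1-\ka}.
\]
This is at most $(gp)^{3/4}$ for $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.flow}]
Let $\mathcal A_k$ be the set of $(\mu_J,F_J)$ for which (A$_j$) holds for $k\le j\le J$. By Proposition~\ref{p.close}, the conditions (B$_j$) then hold too. For fixed $J$, each step of the flow is continuous in the bare parameters. Hence $\mathcal A_k$ is compact, and $\mu'_k,F'_k$ are continuous on it. Put $G_k=F_k-F_*$ and $\mathsf A=-{\rm Id}-b^{-1}D\beta(F_*)$. By \eqref{e.par}, Theorem~\ref{t.exp} and $\beta(F_*)=-bF_*$, we have on $\mathcal A_k$
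\begin{equation}\label{e.lin}
\mu_{k-1}=L^2\mu_k+r_k,\qquad G_{k-1}=(1+\mathsf A/k)G_k+s_k,
\end{equation}
with $|r_k|\le Ck^{-19/20}$, $|s_k|\le Ck^{-6/5}$ for $k<J$, and $|s_J|\le CJ^{-4/5}$. By Tietze's theorem, we extend $r_k,s_k$ to continuous functions of all bare parameters, with the same bounds.

Given these functions, we regard \eqref{e.lin} as a linear system and select a solution $(\hat\mu_k,\hat G_k)_{k_0\le k\le J}$. We impose $\hat\mu_{k_0}=0$, so that $|\hat\mu_k|\le\sum_{j\le k}L^{-2(k-j+1)}|r_j|\le Ck^{-19/20}$. Choose $\gamma\in(\frac1{10},\frac15)$ which is not the real part of an eigenvalue of $\mathsf A$. We impose $\hat G_J=0$ on the spectral subspace where the real parts are less than $\gamma$, and $\hat G_{k_0}=0$ on the complementary one. The propagator from $j$ to $k$ is bounded by $C(j/k)^\gamma$, for $j\ge k$ on the first subspace and for $j\le k$ on the second. Hence $|\hat G_k|\le Ck^{-\gamma}\sum_jj^\gamma|s_j|\le Ck^{-\gamma}$.

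For $k_0$ large, $(\hat\mu_k,F_*+\hat G_k)$ therefore satisfies (A$_k$) for every $k$. In particular, the continuous map $(\mu_J,F_J)\mapsto(\hat\mu_J,F_*+\hat G_J)$ sends the convex compact set $\mathcal A_J$ into itself. It has a fixed point by Brouwer's theorem. At this point, downward induction on $k$ shows that the bare parameters lie in $\mathcal A_k$ and that $(\mu_k,G_k)=(\hat\mu_k,\hat G_k)$.
\end{proof}

\section{A priori estimate on $u$}\label{s.u}

We fix the bare parameters given by Theorem~\ref{t.flow}. In this section we use coercivity to show that every solution of \eqref{e.reg} follows the effective equations.

Let $\eps\in(0,1)$ be a constant depending only on $L$ and $R$, chosen below. Call level $j$ \emph{good} if $w^{-1}*h_j\le\eps^j$ on $Q_{4L^j}$. The values of $w^{-1}*h_j$ on a unit box are comparable, so \eqref{e.defect} gives
\begin{equation}\label{e.good}
\mathbb P(\text{level $j$ is not good})\ls L^{6j}\eps^{-j}3^{-\delta/(2g_j)}\le L^{-Aj},
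\end{equation}
where $A$ is as large as we wish if $N$ is large. For $s\in[0,1]$, let $D_j^s$ be the ball $Q_r$ with $r=L^j(3-(1+s)2^{-j})$. Thus $D_j^1=LD^0_{j-1}$. Given a function $\ph_j$, we write $\cE_j=\cL_j\ph_j-\Xi_j-\bar W_j(\ph_j)$.

\begin{thm}\label{t.u}
Suppose that the levels $k,\dots,J$ are good, with $k\ge k_0$, and let $u$ solve \eqref{e.reg} on $Q_4$. There are smooth functions $\ph_j$ on $\R^5$, $k\le j\le J$, with $|\ph_j|\le R/2$ and the following properties.

\emph{(1)} $\ph_J=\sqrt{g_J}L^{-J}u(L^{-J}\cdot)$ on $Q_{3L^J}$. For $j>k$, we have $\ph_{j-1}=a_jL\ph_j^-(L\,\cdot)$, where $\ph_j^-=\Pi_-(\mathbf 1_{D_j^{1/2}}\ph_j)$.

\emph{(2)} $|\cE_j|\le h_j+\eps^j$ on $D_j^0$, and $|\cE_j|\le h_j+C$ everywhere.

\emph{(3)} For $j>k$, the function $\Delta_j=\ph_j-\ph_j^--\Theta_j(\ph_j^-)$ satisfies
\[
|\Delta_j|\le\nu*\bigl(\mathbf 1_{\R^5\setminus D_j^{1/2}}+h_j+|\cE_j|\bigr)
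\]
for a deterministic measure $\nu$ with $\int w\,d\nu\ls1$.
\end{thm}

\begin{proof}
The boundaries of the sets $D_j^s$ used below are at mutual distance at least $\frac18(L/2)^j$. Since $k_0$ is large, the tails of our kernels beyond this distance contribute less than $\eps^j$.

\emph{Step 1.} We construct $\ph_J$. Since $\Xi_J=P\Xi_J$ and level $J$ is good, $|\Xi_J|\le C_LR^4$ on $Q_{4L^J}$. By (A$_J$) and Young's inequality, the rescaled solution $\ph$ satisfies
\begin{equation}\label{e.bare}
|\cL\ph+F_*(\ph)|\le\tfrac c2|\ph|^3+R^4+|\Xi_J| .
\end{equation}
Lemma~\ref{l.max} gives $|\ph|\le C_LR^{4/3}$ on $Q_{3.8L^J}$. Interior regularity then bounds $\nabla\ph$ on $Q_{3.5L^J}$. We let $\ph_J$ be $\ph$ times a smooth cutoff between $Q_{3L^J}$ and $Q_{3.5L^J}$. Then (2) holds for $j=J$.

\emph{Step 2.} Assume that $\ph=\ph_j$ has been constructed. We claim that
\begin{equation}\label{e.gain}
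|\ph|\le C_LR^{4/3}\quad\text{on }D_j^{1/2}.
\end{equation}
For $j=J$ this is Step 1. For $j<J$ we have $P\ph=\ph$, and so $\cL_j\ph=P(\Xi_j+\bar W_j(\ph)+\cE_j)$. Recall that $|\bar W_j(\ph)+\Pi F_j(\ph)|\le C_LR^4$. Since level $j$ is good, we get on $D_j^{1/8}$
\[
|\cL_j\ph+\Pi F_j(\ph)|\le C_LR^4,\qquad|(1-\Pi_-)\ph|=|K_jP(\Xi_j+\bar W_j(\ph)+\cE_j)|\le C_LR^3 .
\]
The function $F_j(\Pi_-\ph)$ is fixed by $\Pi$. Hence $(1-\Pi)F_j(\ph)=(1-\Pi)(F_j(\ph)-F_j(\Pi_-\ph))$ is bounded by $C_LR^5$ on $D_j^{1/4}$. By (A$_j$), (B$_j$) and Bernstein's inequality, we may replace $F_j$ and $\cL_j$ by $F_*$ and $\cL$. Thus $|\cL\ph+F_*(\ph)|\le C_LR^4$ on $D_j^{1/4}$, and Lemma~\ref{l.max} gives \eqref{e.gain}. For $R$ small, the function $\ph_{j-1}$ defined in (1) therefore satisfies $|\ph_{j-1}|\le R/2$.

\emph{Step 3.} Let $\ph^{\rm out}=\ph\,\mathbf 1_{\R^5\setminus D_j^{1/2}}$, and drop the index $j$ except on $\cL_j$. Subtracting \eqref{e.fix} from $(1-\Pi_-)\ph=X+K(\bar W(\ph)+\cE)$, we find
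\[
\Delta=\Pi_-\ph^{\rm out}+(X-\bar X)+K\cE+K\bigl[\bar W(\ph)-\bar W(\ph-\Delta)\bigr].
\]
Both $\ph$ and $\ph-\Delta$ are bounded by $R/2$. The last term is thus at most $\nu_1*|\Delta|$, with $\int w\,d\nu_1\le C_LR^2\le\frac12$. A Neumann series gives (3).

Since $(W+I)(\ph^-)=\bar W(\ph-\Delta)+(W-\bar W)(\ph^-)$, we also have
\begin{multline*}
\cL_j\ph^--\Pi_-\Xi-\Pi_-(W+I)(\ph^-)\\
=\Pi_-\bigl[\cE+\bar W(\ph)-\bar W(\ph-\Delta)-(W-\bar W)(\ph^-)\bigr]-\cL_j\Pi_-\ph^{\rm out}.
\end{multline*}
By (3), the right-hand side is $\ls w^{-1}*(\mathbf 1_{\R^5\setminus D_j^{1/2}}+h+|\cE|)$, which is $\ls\eps^j$ on $D_j^1$. By \eqref{e.step}, the left-hand side rescales to $\cL_{j-1}\ph_{j-1}-\Xi_{j-1}-W_{j-1}(\ph_{j-1})$. Hence $|\cE_{j-1}|\le h_{j-1}+C_1\eps^j$ on $D^0_{j-1}$, with $C_1$ depending only on $L$ and $R$. We choose $\eps<1/C_1$. The global bound in (2) follows from the definition of $\cE_{j-1}$ and Bernstein's inequality.
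\end{proof}

\section{Conclusion}\label{s.conc}

\begin{proof}[Proof of part (1) of Theorem~\ref{t.main}]
Suppose first that level $J$ is good. Let $k_*\ge k_0$ be minimal such that the levels $k_*,\dots,J$ are good. The functions $u^j=g_j^{-1/2}L^j\ph_j(L^j\cdot)$ satisfy $u^J=u$ on $Q_3$, and $u^{j-1}=\Pi_{j-1}(\mathbf 1_Du^j)$ for some $D\supset Q_2$. For $\eta$ supported in $Q_2$ and $k_*\le k\le J$, it follows that
\begin{equation}\label{e.tele}
|\la u-u^k,\eta\ra|\le\sum_{j>k}g_j^{-1/2}L^j\|\eta-\Pi_{j-1}\eta\|_{L^1}.
\end{equation}
For $\eta_z^\lambda$, the last norm is at most $C(L^j\lambda)^{-2}$. Taking $k=J\wedge(k_*\vee\lceil\log_L(1/\lambda)\rceil)$, we obtain $|\la u,\eta^\lambda_z\ra|\le C\sqrt kL^k$. This is the desired bound with $\mathcal K_J=C\sqrt{k_*}L^{k_*}$. If level $J$ is not good, then \eqref{e.bare} and Lemma~\ref{l.max} allow us to take $\mathcal K_J=C\sqrt JL^J(1+\sup_{Q_{4L^J}}|\Xi_J|)$. The moments of order $p_0$ are bounded by \eqref{e.good} and the Cauchy--Schwarz inequality, once $A$ is large.
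\end{proof}

As in \cite{GH}, we detect non-Gaussianity through a fourth cumulant at small scales. We test against a wave and its third harmonic, which makes all Gaussian pairings vanish. Let $\chi\ne0$ be a Schwartz function with compact spectrum, and let $\zeta'\in\R^4$ with $|\zeta'|=\frac16$. For a small $s>0$, set
\[
\psi(z)=\exp(i\zeta'\cdot x)\chi(sz),\qquad\psi_1=\psi_2=\psi_3=\psi,\qquad\psi_0=\bar\psi^3 .
\]
The spectra of these functions lie in $\{0<|\zeta|<1\}$. For $i\neq i'$, the spectrum of $\psi_i$ is disjoint from minus that of $\psi_{i'}$. With $e$ as in Proposition~\ref{p.F}, let
\[
c_*=-6\,e\cdot F_*(e)\int\Bigl[\psi_0(\cL^{-1}\psi)^3+3\psi(\cL^{-1}\psi_0)(\cL^{-1}\psi)^2\Bigr].
\]
As $s\to0$, the integral is asymptotic to $\frac43|\zeta'|^{-6}\int|\psi|^6$. We fix $s$ such that $c_*\ne0$. Pairings below are complex bilinear.

\begin{prop}\label{p.four}
Let $u$ be a stationary solution of \eqref{e.reg}, $u^{(k)}=\sqrt{g_k}L^{-k}u(L^{-k}\cdot)$, and $A_i=\la\cL_ku^{(k)},\psi_ie\ra$. Then
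\[
\E[A_0A_1A_2A_3]=g_k^3(c_*+o(1))\qquad\text{as }k\to\infty,
\]
uniformly over $J>k$ and $u$.
\end{prop}

\begin{proof}
On the event that all levels $j\ge k/2$ are good, let $\ph_j$ be given by Theorem~\ref{t.u}. Off this event, set $\ph_j=0$.

\emph{Step 1.} We show that replacing $u^{(k)}$ by $\ph_k$ changes $A_i$ by less than any power of $k^{-1}$ in $L^4$. Write $A_i=\la u,\Psi\ra$. By part (1) of Theorem~\ref{t.main} and stationarity, $\|\la u,\eta\ra\|_8$ is bounded by a fixed Schwartz seminorm of $\eta$. By \eqref{e.good}, the bad event is then negligible. Let $\chi_1$ be a smooth cutoff between $Q_1$ and $Q_2$. The function $(1-\chi_1)\Psi$ is smaller than any power of $L^{-k}$ in every Schwartz seminorm, and $(1-\Pi_j)\Psi=0$ for $j\ge k$. The claim follows from \eqref{e.tele} applied to $\chi_1\Psi$.

\emph{Step 2.} For non-stationary fields, we now allow a polynomial weight in $z$ in the notation $\cO(d)$. We claim that
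\begin{equation}\label{e.Phi}
\ph_k=\Phi+\cO(\tfrac32),\qquad\Phi:=\sqrt{g_k}\,\Pi\cL^{-1}\xi_k .
\end{equation}
Consider the identity $\ph_j=\ph_j^-+\Theta_j(\ph_j^-)+\Delta_j$ in the norm $\sup_z(1+|z|)^{-1}\|\cdot(z)\|_p$. By Theorem~\ref{t.u}, \eqref{e.defect} and \eqref{e.good}, $\Delta_j$ is exponentially small in $k$. The map $\Theta_j$ is $C_LR^2$-Lipschitz, and $\theta_j=\cO(1)$. The norm of $\ph_j$ is therefore at most $\cO(1)$ plus half that of $\ph_{j-1}$. Hence $\ph_j=\cO(1)$ for $2k/3\le j\le k$. Lemma~\ref{l.size} then gives, for $3k/4\le j\le k$,
\[
\Theta_j(\ph_j^-)=\theta_j+\cO(\tfrac{14}5)=\sqrt{g_j}(\Pi-\Pi_-)\cL^{-1}\xi_j+\cO(\tfrac32).
\]
We sum over these levels, each rescaling contributing a factor at most $1/L$, and obtain \eqref{e.Phi}.

\emph{Step 3.} By \eqref{e.Phi}, Lemma~\ref{l.size} and the bound on $\cE_k$, we have in $L^4$
\[
A_i=\la\Xi_k+f_k+B,\psi_ie\ra+\cO(\tfrac{33}{10}),\qquad B=W_k^1\Phi+W_k^2(\Phi,\Phi)-\Pi F_k(\Phi).
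\]
Here $\Xi_k=\cO(1)$, $B=\cO(\frac{14}5)$, and $f_k=\cO(2)$ by Proposition~\ref{p.close}. The Gaussian variables $\gamma_i=\la\Xi_k,\psi_ie\ra$ are independent of $\cG_k$, hence of $W_k$, and $\E[\gamma_i\gamma_{i'}]=0$ for $i\ne i'$. Expand the product of the $A_i$. Among the terms made of $\Xi_k$ and $f_k$ only, all have mean zero except the product of four $f_k$, which is $\cO(8)$. Counting exponents in the other terms, we get
\[
\E[A_0A_1A_2A_3]=\sum_{i=0}^3\E\Bigl[\la B,\psi_ie\ra\prod_{i'\ne i}\gamma_{i'}\Bigr]+\cO(\tfrac{63}{10}).
\]
The product of three $\gamma$'s is a Wick product. Conditionally on $\cG_k$, it is orthogonal to the first two terms of $B$. For the third term we use $\E[\Phi(z)\gamma_i]=g_k(\cL^{-1}\psi_i)(z)\,e$. This gives $g_k^3c_*$ with $F_k$ in place of $F_*$, and (A$_k$) completes the proof.
\end{proof}

\begin{proof}[Proof of part (2) of Theorem~\ref{t.main}]
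Fix $J$, and solve \eqref{e.reg} on large cylinders with zero initial and boundary data. The solutions exist globally, by coercivity. By \eqref{e.bare}, Lemma~\ref{l.max} and interior regularity, their local $C^r$ norms away from the boundary are controlled by local norms of $\Pi_J\xi$. Averaging the law of $(u,\xi)$ over translations and extracting a limit gives a stationary solution.

By part (1) and stationarity, the stationary solutions have bounded eighth moments in a weighted Sobolev space of negative order, uniformly in $J$. Hence they are tight. Let $u$ be a limit point. Choose $k$ so large that the error $o(1)$ in Proposition~\ref{p.four} is at most $|c_*|/2$. Along a further subsequence, the coefficients of $\cL_k$ converge. By uniform integrability, the corresponding linear functionals $A_i$ of $u$ satisfy $\E[A_0A_1A_2A_3]\neq0$. Since $u$ is stationary, the spectral conditions on the $\psi_i$ give $\E A_i=0$ and $\E[A_iA_{i'}]=0$ for $i\ne i'$. By Wick's formula, $u$ is not Gaussian.
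\end{proof}

\appendix
\section{Averages of local fields and the maximum principle}

The first lemma rests on a moment inequality of the type proved by Lata\l a \cite{La}. We include a short proof. Let $\mathcal F_{z,r}$ be generated by a white noise restricted to $z+Q_r$, with $\mathcal F_{z,0}$ trivial.

\begin{lem}\label{l.avg}
Let $p$ be even, $\alpha\in(0,\frac23]$ and $\ka\in(0,1)$. Let $U$ be a real random field such that, for all $z$, all even $s\le p$ and all $r\ge0$,
\[
\|U(z)\|_2\le\sigma,\qquad\|U(z)\|_s\le A(s/p)^\alpha,\qquad\|U(z)-\E[U(z)\mid\mathcal F_{z,r}]\|_p\le\Lambda e^{-c\sqrt r}.
\]
Then, with $M=L^{6i}$ and $C$ depending only on $c$, $\ka$ and $\pi$,
\[
\Bigl\|\frac1M\int\pi(L^{-i}z)(U-\E U)(z)\,dz\Bigr\|_p\le C\Lambda^\ka\Bigl[\bigl(1\wedge\tfrac pM\bigr)^{1/2}\sigma^{1-\ka}+(AM^{-\alpha})^{1-\ka}\Bigr].
\]
\end{lem}
\begin{proof}
\emph{Step 1.} Let $Z_1,\dots,Z_M$ be independent and centred, and let them satisfy the first two bounds. Put $x=p/M$ and $B=(1\wedge x)^{1/2}\sigma+AM^{-\alpha}$. We claim that $\|\sum Z_l\|_p\le CMB$. By symmetrisation, we may assume that the $Z_l$ are symmetric. Let $t=x/(10B)$. Then $t^2\sigma^2/2\le(e^x-1)/100$. For even $s\in[4,p]$, since $(1-\alpha)s\ge1$,
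\[
\frac{t^s\E Z_l^s}{s!}\le\Bigl(\frac e{10}\Bigr)^s\Bigl(\frac xs\Bigr)^{(1-\alpha)s}\le\Bigl(\frac e{10}\Bigr)^s(e^x-1).
\]
Therefore
\[
\frac{t^p}{p!}\E\Bigl(\sum_lZ_l\Bigr)^p\le\prod_l\sum_{s\le p}\frac{t^s\E Z_l^s}{s!}\le e^{xM}=e^p,
\]
which proves the claim.

\emph{Step 2.} Write $U-\E U=\sum_{r\ge1}U_r$, where $U_r(z)=\E[U(z)\mid\mathcal F_{z,r}]-\E[U(z)\mid\mathcal F_{z,r-1}]$. For $s\le p$,
\[
\|U_r(z)\|_s\le2\|U(z)\|_s^{1-\ka}\Lambda^\ka e^{-c\ka\sqrt{r-1}} .
\]
Write the integral as an average of sums over translates of $\mathbb Z^5$. Split each lattice into parabolic boxes of $M$ points; the suprema of $|\pi(L^{-i}\cdot)|$ over these boxes are summable. Each box splits into $O(r^6)$ classes, in each of which the variables $U_r(z)$ are independent. We apply Step 1 to each class, with exponent $\alpha(1-\ka)$, and sum over classes, boxes and $r$.
\end{proof}

The second lemma is a vector-valued form of the interior bound used in \cite{MoW}.

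\begin{lem}\label{l.max}
Let $F_*$ be coercive with constant $c$. If $\ph$ is smooth and $|\cL\ph+F_*(\ph)|\le\frac c2|\ph|^3+E$ on $Q_{3r}$, for a constant $E\ge0$, then $|\ph(0)|\le C(r^{-1}+E^{1/3})$, where $C$ depends only on $c$.
\end{lem}
\begin{proof}
On $\{-r^2<t\le0,\ |x|<r\}$, let
\[
\psi=A\Bigl[(t+r^2)^{-1/2}+\frac r{r^2-|x|^2}+E^{1/3}\Bigr].
\]
For $A$ large in terms of $c$, we have $\cL\psi\ge-\frac c2\psi^3+E$. Suppose that $|\ph|-\psi$ is positive somewhere. Since $\psi$ blows up at the parabolic boundary, it attains a positive maximum at some $z$. Let $l$ be the linear form associated with $\ph(z)$ by coercivity. Then $l(\ph)-\psi$ is also maximal at $z$, so $\cL(l(\ph)-\psi)(z)\ge0$. But at $z$,
\[
\cL\,l(\ph)\le-\tfrac c2|\ph|^3+E<-\tfrac c2\psi^3+E\le\cL\psi,
\]
a contradiction. Hence $|\ph(0)|\le\psi(0)$.
\end{proof}

\end{document}
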